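\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{mainone}{Theorem A}
\newtheorem*{maintwo}{Theorem B}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\prob}{\mathbb P}
\newcommand{\expt}{\mathbb E}
\newcommand{\bx}{\mathbf x}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bB}{\mathbf B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\fX}{\mathfrak X}
\newcommand{\eps}{\varepsilon}
\newcommand{\me}{\mathrm e}
\newcommand{\dif}{\mathrm d}
\newcommand{\indi}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\Div}{\operatorname{div}}

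\title{\large\bf THE INFINITE PLANAR COULOMB DIFFUSION:\\ UNIQUENESS, CONVERGENCE AND DATA AT INFINITY}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider infinitely many Brownian particles in the plane with Coulomb repulsion, started from a deterministic configuration. At $\beta=2$ this is the Ginibre interacting Brownian motion. For every $\beta>0$ we prove that the infinite system of stochastic differential equations is well posed in law, and defines a strong Markov process, on an explicit space of configurations. This space contains the lattices and all their separated bounded perturbations. Earlier uniqueness theorems apply only to almost every equilibrium configuration. We also prove that the finite systems converge to this process up to a common translation. When the Coulomb sums converge in principal value we compute the translation. It depends on the approximating sequence through exactly two vectors, a tail of reciprocal sums and the centre of mass. This answers, in the plane, a question of Assiotis and Li.
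\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Setting and motivation}
The planar counterpart of Dyson Brownian motion is the system
\begin{equation}\label{eq:finite}
 \dif X_i^N=\dif B_i+\frac\beta2\Big\{\sum_{j\ne i}K\big(X_i^N-X_j^N\big)-X_i^N\Big\}\dif t,
 \qquad K(x)=\frac{x}{|x|^2},
\end{equation}
of $N$ particles in $\R^2$ driven by independent planar Brownian motions. For every $\beta>0$ it has a unique strong solution, without collisions \cite{BCF}. Its invariant law is the two-dimensional Coulomb gas, which at $\beta=2$ is the Ginibre ensemble. The particles fill the disc of radius $\sqrt N$ with density $1/\pi$, so one can let $N\to\infty$ without rescaling. We ask whether the dynamics converge, whether the limiting equations determine the limit, and which data they need to do so.

On the line these questions have been answered for explicit initial configurations by Katori and Tanemura \cite{KT}, Tsai \cite{Tsai}, and Assiotis and Li \cite{AL}. The last of these works shows that the limit remembers data at infinity which the limiting configuration does not contain. The arguments use the ordering of the particles or a determinantal structure in space-time, and neither is available for \eqref{eq:finite}.

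In the plane, Osada \cite{O12,O13} constructed the reversible Ginibre dynamics, and Osada and Tanemura \cite{OT} obtained unique strong solutions. H.~Osada and S.~Osada \cite{OO} extended this theory to all $\beta>0$ and all dimensions $d\ge2$, and Suzuki \cite{Suzuki} computed the Ginibre spectral gap. These results rest on an equilibrium measure and hold for almost every initial configuration. They do not say what happens when the particles start from a given configuration, such as a lattice. The non-equilibrium theory of Fritz \cite{Fritz} does treat given configurations, but for smooth potentials of finite range. Assiotis and Li \cite[Section 1.4]{AL} therefore asked for explicit classes of deterministic initial configurations for Coulomb dynamics, and whether their finite approximations need further data at infinity. We answer both questions in dimension two.

\subsection{Main results}
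Theorem A concerns the infinite system and Theorem B its finite approximations. Throughout, $\jb x=2+|x|$ and $\eps=1/40$. Limits $r\to\infty$ are taken along the dyadic numbers $1,2,4,\dots$.

\smallskip\noindent\textbf{Tempered configurations.}
Fix a smooth radial function $\phi\ge0$, supported in $B(0,1/2)$ and positive on $\overline{B(0,1/4)}$, with $\int\phi^2=1$. Put
\[
 \phi_s=\phi(\cdot/s),\qquad \Phi=\phi*\phi,\qquad K_r=\Phi(\cdot/r)K,\qquad K_r(0)=0.
\]
Since $\Phi(0)=1$, the kernel $K_r$ is the Coulomb force cut off smoothly at distance $r$. Let $\bx=(x_i)_{i\in\N}$ be a locally finite sequence of distinct points. Its discrepancy at scale $s$ and its energy in the disc $B(z,r)$ are
\begin{align}
 D_s(y)&=\sum_i\phi_s(y-x_i)-\frac1\pi\int\phi_s,\notag\\
 \cE(z,r)&=r^2+\sum_{\substack{i\ne j\\x_i\in B(z,r)}}\log_+\frac1{|x_i-x_j|}
 +\int_1^r\int_{B(z,r)}D_s(y)^2\,\dif y\,\frac{\dif s}{s^3}.\label{eq:energy}
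\end{align}
Our state space $\fX$ consists of the configurations for which
\[
 \|\bx\|=\sup\big\{r^{-2}\cE(z,r):z\in\R^2,\ r\ge2\jb z^\eps\big\}<\infty.
\]
It contains every uniformly separated configuration obtained from a lattice of density $1/\pi$ by bounded displacements; see Lemma~\ref{lem:examples}.

\smallskip\noindent\textbf{The infinite system.}
For $\bx\in\fX$ the renormalised force
\begin{equation}\label{eq:force}
 b_i(\bx)=\lim_{r\to\infty}\Big\{\sum_jK_r(x_i-x_j)-\sum_j(K_r-K_1)(-x_j)\Big\}
\end{equation}
exists by Lemma~\ref{lem:field}. The subtracted sum does not depend on $i$. We denote its limit by $p(\bx)$ when this limit exists, as it does for lattices. We study the equations
\begin{equation}\label{eq:isde}
 X_i(t)=x_i+B_i(t)+\frac\beta2\int_0^tb_i(\bX(s))\,\dif s,\qquad i\in\N.
\end{equation}
Solutions are weak: $\bX$ is continuous and adapted to a filtration, satisfying the usual conditions, for which the $B_i$ are independent Brownian motions. A solution is \emph{tempered} if, almost surely, for every $T$,
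\begin{equation}\label{eq:tempered}
 \sup_{t\le T}\|\bX(t)\|<\infty,\qquad
 \sup_i\jb{x_i}^{-2\eps}\int_0^T|b_i(\bX(t))|^2\dif t<\infty.
\end{equation}
These are local bounds on the energy and on its dissipation. No moment bound is assumed, nor any relation to an equilibrium measure.

A \emph{solution with shift $\Theta$} satisfies \eqref{eq:isde} with a common continuous adapted process $\Theta(t)$, $\Theta(0)=0$, added on the right. The choice $\Theta=\frac\beta2\int p(\bX)\dif s$ gives Osada's equation \cite{O12} with a smooth cutoff:
\begin{equation}\label{eq:pv}
 \dif X_i=\dif B_i+\frac\beta2\lim_{r\to\infty}\sum_jK_r(X_i-X_j)\,\dif t.
\end{equation}

We write $\bx^n\to\bx$ if every coordinate converges and the counting measures converge vaguely. Processes converge in law in $C([0,\infty);\R^2)^\N$.

\begin{mainone}
Let $\beta>0$ and $\bx\in\fX$.
\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=*]
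\item Equation \eqref{eq:isde} has a tempered solution, and all tempered solutions have the same law $P_\bx$.
\item The family $(P_\bx)_{\bx\in\fX}$ is strong Markov. If $\bx^n\to\bx$ and $\sup_n\|\bx^n\|<\infty$, then $P_{\bx^n}\to P_\bx$ weakly.
\item Every tempered solution with a shift is a common translate of a process with law $P_\bx$. In particular the law of $(X_i-X_j)_{i,j}$ depends only on $\bx$ and $\beta$.
\item If $p(\bx)$ exists, then \eqref{eq:pv} has a tempered solution $\bX^{\rm pv}$, unique in law.
\end{enumerate}
\end{mainone}
\begin{proof}
Uniqueness in (i) is Theorem~\ref{thm:unique}. Existence follows from Proposition~\ref{prop:convergence} and Lemma~\ref{lem:truncation}. Parts (ii), (iii) and (iv) are Proposition~\ref{prop:markov}, Lemma~\ref{lem:shift} and Corollary~\ref{cor:pv}.
\end{proof}

\smallskip\noindent\textbf{Finite approximations.}
Let $\bx^N$ consist of $N$ distinct points, labelled by a subset of $\N$, where $N$ runs through an unbounded set. We call $(\bx^N)$ an \emph{admissible approximation} of $\bx\in\fX$ if $\bx^N\to\bx$ and, for some $A<\infty$ and all $N$,
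\begin{align}
 &\cE(z,r)\le Ar^2\quad\text{whenever }r\ge2\jb z^\eps\text{ and }|z|+r\le\tfrac12\sqrt N,\label{eq:H1}\\
 &\cW(\bx^N):=-\sum_{i<j}\log|x_i^N-x_j^N|+\frac12\sum_i|x_i^N|^2-\frac38N^2+\frac14N^2\log N\le AN^{9/8}.\label{eq:H2}
\end{align}
The restrictions of any $\bx\in\fX$ to large centred discs are admissible, by Lemma~\ref{lem:truncation}.

\begin{maintwo}
Let $\beta>0$, let $(\bx^N)$ be an admissible approximation of $\bx\in\fX$, and let $\bX^N$ solve \eqref{eq:finite} from $\bx^N$.
\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=*]
\item With the common translation $\Theta^N$ defined in \eqref{eq:frame}, the law of $(X_i^N-\Theta^N)_i$ converges to $P_\bx$.
\item Suppose that $p(\bx)$ exists, and so do
\[
 \gamma=\lim_N\sum_j(K-K_1)(-x_j^N)-p(\bx),\qquad \xi=\lim_N\frac1N\sum_jx_j^N.
\]
Then $\bX^N$ converges in law to
\begin{equation}\label{eq:limit}
 \Big(X_i^{\rm pv}(t)+\frac\gamma2\big(1-\me^{-\beta t}\big)-\frac\xi2\big(1-\me^{-\beta t/2}\big)^2\Big)_{i\in\N,\ t\ge0}.
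\end{equation}
\item If $\bx$ is a lattice of density $1/\pi$, every pair $(\gamma,\xi)\in\R^2\times\R^2$ occurs, and distinct pairs give distinct limits.
\end{enumerate}
\end{maintwo}
\begin{proof}
These are Propositions~\ref{prop:convergence}, \ref{prop:data} and~\ref{prop:realise}.
\end{proof}

\smallskip\noindent\textbf{Relation to previous results.}
As far as we know, Theorem~A is the first uniqueness theorem for an infinite Brownian Coulomb system in dimension greater than one from prescribed deterministic data. It is new already for $\beta=2$ and a lattice. Our conclusion is uniqueness in law, whereas \cite{OT,OO} give pathwise uniqueness from almost every equilibrium configuration.

Theorem~B is a planar analogue of \cite[Theorem B]{AL}, and $\gamma$ corresponds to the reciprocal discrepancy found there. In the plane the drift caused by $\gamma$ is screened at rate $\beta$. The second vector $\xi$ has no counterpart in that theorem. It enters because the whole droplet relaxes on the same time scale as a single particle.

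\subsection{Strategy of proof}
The derivative of $K$ is integrable neither at zero nor at infinity, and the potential is not convex. We therefore make no attempt to estimate the distance between two solutions driven by the same noise. We show instead that every solution, near the origin, is close in total variation to one fixed functional of Wiener measure.

Observe the particles only inside a disc which shrinks from a very large radius according to $\dot R=-MR\log R$. Replace the force from the unobserved particles by a prediction made from earlier observations. The predicted system is closed. By Girsanov's theorem the cost of the replacement is the integrated square of the prediction error, summed over the observed particles.

The prediction is accurate because of screening. The part $f_r$ of the field which lives at scale $r$ satisfies
\[
 \dif f_r=-\beta f_r\,\dif t+O(r^{-1}\log)\,\dif t+O(r^{-1})\,\dif(\text{noise}).
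\]
The nonlinear terms are small because they form the divergence of a stress tensor. A particle at distance $D$ from the boundary thus has squared prediction error of order $(D|\dot R|)^{-1}$, and the cost per unit time is of order $R\log R/|\dot R|=1/M$. Since $\int^\infty\dif R/(R\log R)=\infty$, the disc can shrink this fast for any length of time. Letting $M\to\infty$ proves uniqueness. The singularity of $K$ is avoided by never separating a close pair, and by choosing the schedule of the disc at random.

For the finite systems we prove local energy bounds uniformly in $N$, in a frame which moves with the flow. These give tightness, and uniqueness identifies the limit.

Several ingredients are classical. The decomposition of the Coulomb potential into scales goes back to \cite{FdL,HS}, the splitting of the energy to \cite{SS}, and the stress-tensor estimate is of the kind used in \cite{Serfaty}. Closing an energy estimate over all discs follows \cite{FD,Fritz}. That entropy bounds can exclude an influence from infinity in two dimensions is familiar from \cite{HoS,Pfister}, although the prediction scheme is, to our knowledge, new. Uniqueness up to a common translation has a parallel for bounded planar Euler flows \cite{Kelliher}.

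\subsection{Future directions}
We do not prove pathwise uniqueness, and we do not know whether the solutions are strong. The local laws of \cite{AS} suggest that equilibrium configurations belong to $\fX$, and that our process extends the reversible one of \cite{O13,OO}. We do not prove this here. In dimension three the cost of our prediction diverges, so a better predictor is needed.

\subsection{Organisation of the paper}
Section~\ref{sec:prelim} collects deterministic estimates, and Section~\ref{sec:far} derives the relaxation of the far field. Uniqueness is proved in Section~\ref{sec:unique}. Section~\ref{sec:bounds} contains the bounds for the finite systems, Section~\ref{sec:conv} their convergence and the Markov property, and Section~\ref{sec:data} the identification of the data at infinity.

\section{Preliminaries}\label{sec:prelim}
Put $\alpha=\beta/2$ and $x_{ij}=x_i-x_j$. Let $\mu=\sum_i\delta_{x_i}$ and $\nu=\mu-m$. The background $m$ is $\pi^{-1}\dif x$ for an infinite configuration. For a configuration of $N$ points it is $\pi^{-1}\indi_{B(0,R)}\dif x$ with $R=\sqrt N$. In both cases we set $D_s=\phi_s*\nu$ and define $\cE$ by \eqref{eq:energy}; this does not affect \eqref{eq:H1}. Note that $\cE(z,r)$ increases with the disc $B(z,r)$. We write $\nu(\psi)=\int\psi\,\dif\nu$ and
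\[
 n(y)=1+\mu(B(y,4)),\qquad b_i^1=\sum_jK_1(x_{ij}),\qquad F_{a,b}=(K_b-K_a)*\nu,\qquad f_r=F_{r,2r}.
\]
The kernels $K_b-K_a$ are smooth and odd, so a constant background does not contribute to $F_{a,b}$. Since $\phi_s*\phi_s=s^2\Phi(\cdot/s)$, we have $\partial_sK_s=-s^{-3}\nabla(\phi_s*\phi_s)$. Hence
\begin{equation}\label{eq:scales}
 F_{a,b}=-\int_a^b\nabla\phi_s*D_s\,\frac{\dif s}{s^3}.
\end{equation}
We also use the short-range potential
\[
 U(x)=\int_0^1\Phi(x/s)\frac{\dif s}s=\log_+\frac1{|x|}+O\big(\indi_{|x|\le1}\big).
\]
It satisfies $U\ge0$, $\nabla U=-K_1$ and $\Div K_1=2\pi(\delta_0-\vartheta)$, where $\vartheta$ is smooth, radial, supported in $\overline{B(0,1)}$, and has integral one.

\subsection{Consequences of the energy bound}
The local energy controls both the number of particles and the field.

\begin{lemma}\label{lem:local}
Let $r\ge2$, $Q=\cE(z,8r)$ and $y\in B(z,2r)$. Then
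\begin{align}
 \mu(B(y,s))&\le C(s^2+Q^{1/2}),&&1\le s\le2r,\label{eq:count}\\
 |\nabla^kF_{a,b}(y)|&\le C_ka^{-1-k}Q^{1/2},&&1\le a<b\le2r,\label{eq:deriv}\\
 \int_{B(z,2r)}\big(n^2+|F_{1,r}|^2\big)&\le CQ.\label{eq:L2}
\end{align}
\end{lemma}
\begin{proof}
If $y'\in B(x,s/8)$ and $s\le s'\le2s$, then $\mu(B(x,s/8))\le C\phi_{s'}*\mu(y')$. Averaging the square gives
\begin{equation}\label{eq:count2}
 \mu(B(x,s/8))^2\le C\int_s^{2s}\int_{B(x,s/8)}\big(D_{s'}^2+(\phi_{s'}*m)^2\big)\frac{\dif s'}{s'^3}.
\end{equation}
A covering proves \eqref{eq:count}. Taking $s=1$ and integrating in $x$ bounds $\int n^2$. Next, $|\nabla^{k+1}\phi_s*D_s(y)|\le C_ks^{-k}\|D_s\|_{L^2(B(y,s/2))}$, so \eqref{eq:deriv} follows from \eqref{eq:scales} and Cauchy--Schwarz in $s$. Finally, on $B(z,2r)$ we may replace $D_s$ in \eqref{eq:scales} by $D_s\indi_{B(z,3r)}$. The integral $\int_0^\infty|\omega|^2|\widehat{\phi_s}(\omega)|^2s^{-3}\dif s$ is finite and independent of $\omega\ne0$. Cauchy--Schwarz in $s$ and Plancherel's theorem now bound $\int|F_{1,r}|^2$.
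\end{proof}

Summing over scales constructs the field of a tempered configuration.

\begin{lemma}\label{lem:field}
Let $\|\bx\|\le A$. The limit $F=\lim_{r\to\infty}(F_{1,r}-F_{1,r}(0))$ exists locally uniformly with all derivatives. It is a gradient, and
\begin{equation}\label{eq:structure}
 \Div F=2\pi\,\vartheta*\nu,\qquad b_i=b_i^1+F(x_i).
\end{equation}
Put $F_{>r}=F-F_{1,r}$. For $r\ge2\jb z^\eps$, with $C$ depending only on $A$,
\begin{equation}\label{eq:far}
 \sup_{B(z,2r)}|\nabla F_{>r}|\le\frac Cr,\qquad |F_{>r}(z)|\le C\log(r+\jb z),\qquad
 n(z)+|F(z)|+|\nabla F(z)|\le C\jb z^\eps.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:deriv}, $|\nabla^kf_r|\le C_kr^{-k}$ on $B(z,2r)$ when $r\ge2\jb z^\eps$. This gives the convergence, the formula for $b_i$ and the first bound. For the second, take $r'=r+\jb z$ and write
\[
 F_{>r}(z)=F_{r,r'}(z)+\{F_{>r'}(z)-F_{>r'}(0)\}-F_{1,r'}(0).
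\]
Each dyadic scale contributes $O(1)$ to the first and last terms, and the middle term is $O(1)$. The third bound follows from the first two and Lemma~\ref{lem:local} with $r=2\jb z^\eps$.

With $\vartheta_r=r^{-2}\vartheta(\cdot/r)$ we have $\Div F_{1,r}=2\pi(\vartheta-\vartheta_r)*\nu$. Thus $\vartheta_r*\nu$ converges. Its gradient is locally $O(1/r)$ by \eqref{eq:count}, so the limit is a constant $c$. Convolving with $\phi_s$ gives $\vartheta*D_s=cs^2\int\phi+O(s^{1+\eps})$ on $B(0,s)$. The mean square of $D_s$ over $B(0,4r)$ and $r\le s\le2r$ is $O(r^2)$, so $c=0$.
\end{proof}

In complex notation, the conjugate of $z+F(z)+\sum_jK_1(z-x_j)$ is the logarithmic derivative of an entire function with zeros $x_j$. So $F$ plays the role of the Laguerre--P\'olya function in \cite{AL}. For $a\in\R^2$, the translate $\bx-a$ belongs to $\fX$, with norm bounded locally uniformly in $a$, and
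\begin{equation}\label{eq:covariance}
 b_i(\bx-a)=b_i(\bx)-F(a),\qquad p(\bx-a)=p(\bx)+F(a).
\end{equation}

For a finite configuration we put instead
\[
 F=(K-K_1)*\nu,\qquad F_{>r}=F-F_{1,r},\qquad b_i=\sum_{j\ne i}K(x_{ij})-x_i.
\]
Since $K*m(x)=x$ on $B(0,R)$, the identities \eqref{eq:structure} hold, the second one whenever $|x_i|\le R-1$.

\subsection{The stress estimate}
The next lemma says that, tested against a smooth function, the Coulomb drift is linear up to an error involving second derivatives.

\begin{lemma}\label{lem:stress}
Let $\bx$ be tempered or finite, let $\psi\in C_c^\infty(\R^2)$ and let $c\in\R^2$. With $\psi^*(y)=\sup_{B(y,2)}|\nabla\psi|$,
\begin{equation}\label{eq:test}
 |\nu(\psi)|\le C\int\psi^*\,(n+|F-c|).
\end{equation}
If $m$ has density $1/\pi$ on the $4$-neighbourhood $S$ of the support of $\psi$, then
\begin{equation}\label{eq:stress}
 \Big|\sum_i\nabla\psi(x_i)\cdot b_i+2\nu(\psi)\Big|
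 \le C\|\nabla^2\psi\|_\infty\int_S(n+|F-c|)(n+|F-c|+|c|).
\end{equation}
Both bounds remain true if one constant vector is added to $F$ and to all the $b_i$.
\end{lemma}
\begin{proof}
Put $E=F-c$ and $V=\nabla\psi$. The identity $\nu(\psi)=\nu(\psi-\vartheta*\psi)-\frac1{2\pi}\int V\cdot E$ gives \eqref{eq:test}. Applied to $V$, that bound controls $\sum_iV(x_i)\cdot c=c\cdot\nu(V)$. It remains to treat $b_i-c$.

Since $E$ is a gradient, $E-\vartheta*E=K_1*\vartheta*\nu$. Hence, for $x_i$ in the support of $\psi$,
\[
 b_i-c=\sum_{j\ne i}k(x_{ij})+\vartheta*E(x_i),\qquad k=K_1+\vartheta*K_1.
\]
The kernel $k$ is odd, vanishes for $|x|>2$, and satisfies $|x||k(x)|\le C$. Symmetrising in $i,j$ bounds its contribution by $C\|\nabla V\|_\infty\int_Sn^2$. In the remaining term write $\mu=m+\nu$. The background gives
\[
 \frac1\pi\int V\cdot(\vartheta*E)=-2\nu(\vartheta*\vartheta*\psi)=-2\nu(\psi)+O\Big(\|\nabla V\|_\infty\int_Sn\Big),
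\]
because $\vartheta$ is even. The rest is
\[
 \int E\cdot\vartheta*(V\nu)=\frac1{2\pi}\int(E\cdot V)\Div E+O\Big(\|\nabla V\|_\infty\int_Sn|E|\Big).
\]
Finally $E\Div E=\Div(E\otimes E-\frac12|E|^2I)$, and we integrate by parts. Only \eqref{eq:structure} was used, which proves the last assertion.
\end{proof}

\subsection{Finite configurations and examples}
For a finite configuration define the total energy
\[
 \cT=N+\sum_{i\ne j}\log_+\frac1{|x_{ij}|}+\int_1^\infty\|D_s\|_2^2\frac{\dif s}{s^3}+\sum_i(|x_i|-R)_+^2.
\]
It is equivalent to the excess energy in \eqref{eq:H2}.

\begin{lemma}\label{lem:total}
We have $C^{-1}\cT-CN\le\cW\le C\cT$. Moreover $\int_{B(0,R)}(n^2+|F|^2)\le C\cT$, and $|\nabla^kF_{>r}|\le C_kr^{-1-k}\cT^{1/2}$ everywhere for $r\ge1$.
\end{lemma}
\begin{proof}
Expanding around $m$ gives the splitting
\[
 \cW=-\frac12\iint_{x\ne y}\log|x-y|\,\nu(\dif x)\nu(\dif y)+\sum_i\zeta(x_i).
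\]
Here $\zeta$ vanishes on $B(0,R)$ and equals $\frac12(|x|^2-R^2)-R^2\log(|x|/R)$ outside. It lies between $\frac12(|x|-R)_+^2$ and $(|x|-R)_+^2$. Comparing gradients shows that
\[
 -\log|x|=U(x)+\int_1^\infty(\Phi(x/s)-1)\frac{\dif s}s+\text{const}.
\]
As $\nu$ has total mass zero,
\[
 \cW=\frac12\sum_{i\ne j}U(x_{ij})+\frac12\int_1^\infty\|D_s\|_2^2\frac{\dif s}{s^3}+\sum_i\zeta(x_i)+O(N).
\]
By \eqref{eq:count2}, at most $C(N+\int_1^2\|D_s\|_2^2\dif s)$ pairs are within distance one. This proves the equivalence. The other bounds are proved as in Lemma~\ref{lem:local}.
\end{proof}

We now check that the state space contains the examples mentioned in the introduction.

\begin{lemma}\label{lem:examples}
Let $(q_i)$ enumerate a lattice of density $1/\pi$. If $|x_i-q_i|\le a$ and $|x_{ij}|\ge1/a$ for all $i\ne j$, then $\|\bx\|$ is bounded in terms of $a$ and the lattice.
\end{lemma}
\begin{proof}
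The pair term in \eqref{eq:energy} is $O(r^2)$. Tile the plane by translates of a bounded fundamental cell, and put $u(y)=x_i-y$ on the cell of $q_i$. Then $u$ is bounded and, for $s\ge1$,
\[
 D_s(y)=\frac1\pi\int\{\phi_s(y-y'-u(y'))-\phi_s(y-y')\}\dif y'=-\frac1\pi\nabla\phi_s*u(y)+O(1).
\]
The error contributes $O(r^2)$ to \eqref{eq:energy}. By Plancherel's theorem, as in Lemma~\ref{lem:local}, the main term contributes at most $C\int_{B(z,2r)}|u|^2$.
\end{proof}

Every tempered configuration has an admissible approximation.

\begin{lemma}\label{lem:truncation}
Let $\|\bx\|\le A$, and let $\bx^N$ consist of its points in $B(0,R')$. For large $R'$, \eqref{eq:H1} and \eqref{eq:H2} hold. The constant and the threshold for $R'$ depend only on $A$.
\end{lemma}
\begin{proof}
Put $\rho=R'^\eps$. By \eqref{eq:far}, $n+|F|\le C\rho$ on $B(0,2R')$ for the infinite configuration. Apply \eqref{eq:test} after smoothing the indicator of $B(0,R')$ across a layer of width one. The layer itself is controlled by the bound on $n$.

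The constant test function gives $|N-R'^2|\le C\rho R'$, so $|R-R'|\le C\rho$ and \eqref{eq:H1} holds. The test function $\phi_s(y-\cdot)$ shows that the discrepancy of $\bx^N$ satisfies $|D_s(y)|\le C\rho s$ for $1\le s\le R'$. For $s>R'$ we subtract the constant $\phi_s(y)$, by neutrality, and obtain $|D_s(y)|\le C\rho R'^2/s$. In both cases the annulus between the radii $R$ and $R'$ contributes the same order. Since $D_s$ vanishes for $|y|>2R'+s$, we get $\cT\le C\rho^2R'^2\log R'$. Lemma~\ref{lem:total} gives \eqref{eq:H2}.
\end{proof}

\section{Relaxation of the far field}\label{sec:far}
Fields of the configuration $\bX(t)$ are written $F(t,\cdot)$, $f_r(t,\cdot)$, and so on. The H\"older seminorms of Brownian motion have Gaussian tails, and $\#\{i:|x_i|\le r\}\le Cr^2$. By Borel--Cantelli there is therefore a random finite $A$ such that
\begin{equation}\label{eq:holder}
 |B_i(t)-B_i(s)|\le A\jb{x_i}^\eps|t-s|^{1/3},\qquad i\in\N,\quad s,t\le T.
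\end{equation}
Together with \eqref{eq:tempered}, this shows that only finitely many particles of a tempered solution visit a given bounded set before time $T$. In particular $F(t,y)$ is jointly continuous.

A shift can always be removed by a change of frame.

\begin{lemma}\label{lem:shift}
Let $\bX$ be a tempered solution with shift $\Theta$. There is a continuous adapted process $a$ such that $\bY=\bX-a$ is a tempered solution of \eqref{eq:isde}. If $\bX$ solves \eqref{eq:pv}, then $a(t)=\alpha\int_0^tp(\bY(s))\dif s$.
\end{lemma}
\begin{proof}
By \eqref{eq:far}, the equation $a(t)=\Theta(t)+\alpha\int_0^tF(s,a(s))\dif s$ has a unique global solution, which is adapted. Both assertions follow from \eqref{eq:covariance}.
\end{proof}

The following estimate is the form of screening on which the uniqueness proof rests.

\begin{proposition}\label{prop:relax}
Let $\bX$ be a tempered solution of \eqref{eq:isde}, and let $G_A=\{\sup_{t\le T}\|\bX(t)\|\le A\}$. For $r\ge2\jb z^\eps$ and $0\le u\le u+s\le T$,
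\[
 \expt\Big[\indi_{G_A}\sup_{u\le t\le u+s}\sup_{y\in B(z,r)}\big|f_r(t,y)-\me^{-\beta(t-u)}f_r(u,y)\big|^2\Big]
 \le\frac C{r^2}\big\{s+s^2\log^2(r+\jb z)\big\},
\]
where $C$ depends only on $A,T,\beta$.
\end{proposition}
\begin{proof}
Fix $y\in B(z,r)$ and a multi-index $\kappa$ with $|\kappa|\le2$. Let $\psi$ be a component of $\partial^\kappa(K_{2r}-K_r)(y-\cdot)$. Then $\nu_t(\psi)$ is the corresponding component of $\partial^\kappa f_r(t,y)$, and $\|\nabla^j\psi\|_\infty\le Cr^{-1-|\kappa|-j}$. It\^o's formula gives
\begin{equation}\label{eq:ito}
 \dif\nu_t(\psi)=\{-\beta\nu_t(\psi)+\varrho_t\}\dif t+\sum_i\nabla\psi(X_i)\cdot\dif B_i,
\end{equation}
where
\[
 \varrho_t=\alpha\Big\{\sum_i\nabla\psi(X_i)\cdot b_i+2\nu_t(\psi)\Big\}+\frac12\mu_t(\Delta\psi).
\]
Suppose that $\|\bX(t)\|\le A$, and take $c=F_{>r}(t,z)$. Lemmas~\ref{lem:local} and~\ref{lem:field} give $\int_{B(z,5r)}(n^2+|F-c|^2)\le Cr^2$ and $|c|\le C\log(r+\jb z)$. By \eqref{eq:stress} and \eqref{eq:count},
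\[
 |\varrho_t|\le Cr^{-1-|\kappa|}\log(r+\jb z),\qquad \sum_i|\nabla\psi(X_i)|^2\le Cr^{-2-2|\kappa|}.
\]
Inserting $\indi_{\{\|\bX(t)\|\le A\}}$ in the stochastic integral does not change it on $G_A$. Doob's inequality, applied to $\me^{\beta t}\nu_t(\psi)$, gives the claimed bound for $\partial^\kappa f_r(\cdot,y)$ at the fixed point $y$, with an extra factor $r^{-2|\kappa|}$. We conclude with the Sobolev inequality
\[
 \sup_{B(z,r)}|g|^2\le C\sum_{|\kappa|\le2}r^{2|\kappa|-2}\int_{B(z,r)}|\partial^\kappa g|^2.\qedhere
\]
\end{proof}

In particular, principal values are propagated by the dynamics.

\begin{cor}\label{cor:pv}
Suppose that $p(\bx)$ exists, and let $\bY$ be a tempered solution of \eqref{eq:isde}. Almost surely $F_{1,r}(t,0)\to p(\bY(t))$ locally uniformly in $t$, and $\bY+\alpha\int_0^\cdot p(\bY)\dif s$ is a tempered solution of \eqref{eq:pv}. Every tempered solution of \eqref{eq:pv} has this form.
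\end{cor}
\begin{proof}
By Proposition~\ref{prop:relax}, $\sum_r\sup_{t\le T}|f_r(t,0)-\me^{-\beta t}f_r(0,0)|$ is almost surely finite, the sum being over dyadic $r$. This gives the convergence. The rest follows from \eqref{eq:covariance} and Lemma~\ref{lem:shift}.
\end{proof}

\section{Uniqueness in law}\label{sec:unique}
This section proves the central result of the paper.

\begin{theorem}\label{thm:unique}
Any two tempered solutions of \eqref{eq:isde} from the same $\bx\in\fX$ have the same law.
\end{theorem}

Fix $T$, $A$ and a tempered solution $\bX$. Let $G$ be the event on which \eqref{eq:holder} holds and both suprema in \eqref{eq:tempered} are at most $A$. Then $\prob(G)\to1$ as $A\to\infty$, and on $G$
\begin{equation}\label{eq:move}
 |X_i(t)-X_i(s)|\le C\jb{x_i}^\eps|t-s|^{1/3},\qquad s,t\le T.
\end{equation}
In this section constants depend only on $A,T,\beta$ and $\|\bx\|$.

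\subsection{The shrinking disc}
Choose $M\ge1$, $\theta\in[0,1]$ and a large $R_0$. For $k\ge0$, let $w_k$ be the largest dyadic number not exceeding $R_k^{1/20}$, and put
\[
 R_{k+1}=R_k+5w_k,\qquad\lambda_k=R_k^{-1/20},\qquad\tau_k=\frac{w_k}{MR_k\log R_k}.
\]
Let $t_k$ be the point of $[0,T]$ nearest to $T+\theta-\sum_{l<k}\tau_l$. Then $t_0=T$. Since $\sum_k\tau_k=\infty$, we have $t_k=0$ for large $k$. \emph{Step $k$} is the interval $[t_{k+1},t_k]$, so the steps are run in decreasing order of $k$. During step $k$ the observed radius falls from $R_{k+1}$ to $R_k$. Within a step we write $R,w,\lambda,\tau$ without the index.

Let $J_k=\{j:|x_j|\le R_{k+1}\}$. A label in $J_k$ is \emph{active} in step $k$ if, at time $t_{k+1}$, its particle is joined to one with $|x_i|\le R$ by a chain of particles of $J_k$ with consecutive distances at most $\lambda$. This includes all labels with $|x_i|\le R$. Denote the active set by $I_k$. The other labels in $J_k$ are predicted by
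\[
 \widehat X_j(t)=X_j(t_{k+1})+B_j(t)-B_j(t_{k+1}).
\]
For dyadic $r\ge w$, let $l$ be the least index with $R_l\ge R+5r$. Then $l>k$, and we put $u_r=t_l$.

We record the geometric facts used below.

\begin{lemma}\label{lem:geometry}
If $R_0$ is large enough, independently of $M$ and $\theta$, the following hold on $G$ for $t$ in step $k$ and dyadic $r\ge w$.
\begin{enumerate}[label=\textnormal{(\alph*)},leftmargin=*]
\item A particle which meets $B(0,R+5r)$ during $[0,T]$ stays within $r/10$ of its initial position throughout $[0,T]$.
\item If $i\in I_k$, then $|x_i|\le R+w$, and all particles within distance $w$ of $X_i(t)$ have labels in $J_k$.
\item If $i\in I_k$ and $j\in J_k\setminus I_k$, the segment from $X_j(t)$ to $\widehat X_j(t)$ is at distance at least $\lambda/2$ from $X_i(t)$.
\item $0\le t-u_r\le C(M\log R)^{-1}\log(1+r/R)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from \eqref{eq:move}, since $(R+r)^\eps\ll r$. By \eqref{eq:far}, a unit disc centred in $B(0,2R)$ contains at most $CR^\eps\ll1/\lambda$ particles. A chain therefore cannot leave the unit disc about its starting point, and (b) follows from (a). For $j\in J_k$, both $X_j$ and $B_j$ oscillate during the step by at most $CR^\eps\tau^{1/3}\le\lambda/4$. Active and inactive particles start more than $\lambda$ apart, which gives (c). Finally $R_l\le R+Cr$, and
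\[
 \sum_{j=k}^{l-1}\tau_j\le\frac1{M\log R}\sum_{j=k}^{l-1}\frac{R_{j+1}-R_j}{R_j}\le\frac C{M\log R}\log\frac{R_l}R.\qedhere
\]
\end{proof}

\subsection{The predicted system}
For $i\in I_k$, the true force is
\[
 b_i=\sum_jK_w(X_i-X_j)-F_{1,w}(t,0)+\sum_{r\ge w}\{f_r(t,X_i)-f_r(t,0)\},
\]
where sums over $r$ are dyadic. For $x\in\R^2$ set
\[
 \widehat f_r^{\,x}(t,\cdot)=
 \begin{cases}f_r(t,\cdot),&|x|\le R-3r,\\ \me^{-\beta(t-u_r)}f_r(u_r,\cdot),&\text{otherwise.}\end{cases}
\]
Thus each scale is observed where this is possible, and is otherwise extrapolated from the last time when it was observed. The predicted force is
\begin{align*}
 \widehat b_i={}&\sum_{j\in I_k}K_w(X_i-X_j)+\sum_{j\in J_k\setminus I_k}K_w(X_i-\widehat X_j)-F_{1,w}(t,0)\\
 &+\sum_{r\ge w}\big\{\widehat f_r^{\,x_i}(t,X_i)-\widehat f_r^{\,0}(t,0)\big\}.
\end{align*}
For large $r$ the last summand is $\me^{-\beta t}\{f_r(0,X_i)-f_r(0,0)\}$, so the series and its gradient converge. In step $k$ put $h_i=b_i-\widehat b_i$ for $i\in I_k$, and $h_i=0$ otherwise. These processes are progressively measurable, and they vanish outside a deterministic finite set of labels. Define
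\[
 \Gamma=\sum_i\int_0^T|h_i|^2\dif t,\qquad W_i(t)=B_i(t)+\alpha\int_0^th_i\,\dif s\quad\text{on }\{\Gamma<\infty\}.
\]

The modified noise determines the motion near the origin. This is a deterministic statement.

\begin{lemma}\label{lem:reconstruct}
Let $(\bX,\bB)$ and $(\bX',\bB')$ be two paths which solve \eqref{eq:isde} on $[0,T]$ from $\bx$, belong to $G$, and have finite $\Gamma$. If $W_i=W_i'$ for all $i$, then $X_i=X_i'$ on $[0,T]$ whenever $|x_i|\le R_0$.
\end{lemma}
\begin{proof}
We show by downward induction that $X_i=X_i'$ on $[0,t_k]$ when $|x_i|\le R_k$. This is clear when $t_k=0$. Assume it for all indices $l>k$.

The two paths have the same active set in step $k$. For $j\in J_k\setminus I_k$, the increments of $B_j$ in this step are those of $W_j$, so the predictions $\widehat X_j$ agree. The restriction of $f_r(u_r,\cdot)$ to $B(0,R+2w)$ involves only particles in $B(0,R+4r)$. By Lemma~\ref{lem:geometry}(a) these have $|x_j|\le R+5r\le R_l$, where $u_r=t_l$. Hence the extrapolated fields agree on $B(0,R+2w)$, which contains the active particles. By the same lemma, $F_{1,w}(t,0)$ and the observed fields $f_r(t,X_i)$, $f_r(t,0)$ involve only labels with $|x_j|\le R$, which are active.

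Both families of active particles therefore solve one and the same finite system
\[
 X_i(t)=X_i(t_{k+1})+W_i(t)-W_i(t_{k+1})+\alpha\int_{t_{k+1}}^t\mathfrak b_i\big(s,(X_j(s))_{j\in I_k}\big)\dif s,\qquad i\in I_k.
\]
The particles are distinct, and Lemma~\ref{lem:geometry}(c) holds. So $\mathfrak b$ is Lipschitz in the space variables in a neighbourhood of either path, and the two paths coincide.
\end{proof}

\subsection{The cost of the prediction}
We now show that the modification of the noise is small.

\begin{proposition}\label{prop:cost}
For $R_0$ as in Lemma~\ref{lem:geometry},
\[
 \int_0^1\expt[\indi_G\Gamma]\,\dif\theta\le C\big(M^{-1}+R_0^{-1/3}\big).
\]
\end{proposition}
\begin{proof}
Write $h_i=h_i^{\rm sh}+h_i^{\rm lg}$, where $h_i^{\rm sh}$ comes from the terms in $K_w$. By \eqref{eq:count} at time zero, a disc of radius $2w$ centred in $B(0,2R)$ contains at most $Cw^2$ initial points. Consequently
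\begin{equation}\label{eq:annulus}
 \#\{i:R-D\le|x_i|\le R+5w\}\le CRD,\qquad D\ge w.
\end{equation}

\smallskip\noindent\emph{Step 1: short distances.}
Work on $G$. We have $X_j-\widehat X_j=\alpha\int_{t_{k+1}}^tb_j\dif s$ and $|\nabla K_w(x)|\le C|x|^{-2}$. Lemma~\ref{lem:geometry}(a)--(c) gives
\[
 |h_i^{\rm sh}(t)|\le C\lambda^{-2}\sum_{\substack{j\in J_k\setminus I_k\\|x_{ij}|\le2w}}\int_{t_{k+1}}^{t_k}|b_j|\,\dif s.
\]
Each label has at most $Cw^2$ partners. By Cauchy--Schwarz,
\[
 \sum_i\int_{t_{k+1}}^{t_k}|h_i^{\rm sh}|^2\dif t\le C\lambda^{-4}w^4\tau^2\sum_{R<|x_j|\le R+5w}\int_{t_{k+1}}^{t_k}|b_j|^2\dif s.
\]
A given time in $(0,T)$ belongs to step $k$ for a set of $\theta$ of measure at most $\tau$. By \eqref{eq:annulus} and the definition of $G$, the average of the right side over $\theta$ is at most
\[
 C\lambda^{-4}w^4\tau^3\cdot Rw\cdot R^{2\eps}\le CR^{-2+12/20+2\eps}\le CR^{-4/3}.
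\]
As $R_{k+1}\ge R_k+1$, the sum over $k$ is at most $CR_0^{-1/3}$.

\smallskip\noindent\emph{Step 2: long distances.}
Fix $\theta$, a time $t$ in step $k$, and a label with $|x_i|\le R+w$. Put $D_i=\max\{w,R-|x_i|\}$. Only scales $r\ge D_i/3$ contribute to $h_i^{\rm lg}$, whether they are evaluated at $X_i$ or at the origin. On $G$ we have $X_i(t)\in B(x_i,r)$ for $r\ge w$. Apply Proposition~\ref{prop:relax} with $z=x_i$ and with $z=0$, and use Lemma~\ref{lem:geometry}(d). The contribution of scale $r$, multiplied by $\indi_G$, has $L^2(\prob)$ norm at most
\[
 \frac Cr\Big\{\Big(\frac{\log(1+r/R)}{M\log R}\Big)^{1/2}+\frac{\log(1+r/R)\log(R+r)}{M\log R}\Big\}
 \le\frac C{(MrR\log R)^{1/2}}+\frac C{Mr^{1/4}R^{3/4}}.
\]
Here we used $\log(1+v)\le v$ and $\log(1+v)\{1+\log(1+v)\}\le Cv^{3/4}$ for $v>0$. Minkowski's inequality over dyadic $r\ge D_i/3$ yields
\[
 \expt\big[\indi_G|h_i^{\rm lg}(t)|^2\big]\le\frac C{MD_iR\log R}+\frac C{M^2D_i^{1/2}R^{3/2}}.
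\]
By \eqref{eq:annulus}, $\sum_iD_i^{-1}\le CR\log R$ and $\sum_iD_i^{-1/2}\le CR^{3/2}$. Thus $\sum_i\expt[\indi_G|h_i^{\rm lg}(t)|^2]\le C/M$ for every $t$, and we integrate in time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Let $\bX$ and $\bX'$ be tempered solutions, possibly on different probability spaces. Fix $T$, $A$, $\eta>0$ and a finite set $\Lambda$ of labels. By Proposition~\ref{prop:cost} we can choose $M$, $R_0\ge\max_{i\in\Lambda}|x_i|$ and one value of $\theta$ such that
\[
 \expt[\indi_G\Gamma]+\expt'[\indi_{G'}\Gamma']\le\eta^2.
\]
Let $\sigma$ be the first time at which $\sum_i\int_0^t|h_i|^2\dif s\ge\eta$, or $T$ if there is none. Put
\[
 \widetilde W_i(t)=B_i(t)+\alpha\int_0^{t\wedge\sigma}h_i\,\dif s.
\]
By Girsanov's theorem, $\widetilde W$ is a family of independent Brownian motions under a measure $\widetilde\prob$, and the entropy of $\prob$ relative to $\widetilde\prob$ is at most $\alpha^2\eta/2$. By Pinsker's inequality, the law of $\widetilde W$ under $\prob$ is within $\alpha\sqrt\eta/2$ of Wiener measure in total variation. The same holds for $\widetilde W'$.

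Couple $\widetilde W$ and $\widetilde W'$ maximally, and extend this to a coupling of $(\bX,\bB)$ and $(\bX',\bB')$ by regular conditional distributions. On $\{\Gamma<\eta\}$ we have $\widetilde W=W$, and likewise for the second solution. Lemma~\ref{lem:reconstruct} and Markov's inequality show that $(X_i)_{i\in\Lambda}$ and $(X_i')_{i\in\Lambda}$ agree on $[0,T]$ outside an event of probability at most
\[
 \prob(G^c)+\prob'(G'^c)+\eta+\alpha\sqrt\eta.
\]
Let $\eta\to0$ and then $A\to\infty$.
\end{proof}

\section{Bounds for the finite systems}\label{sec:bounds}
Let $(\bx^N)$ be admissible and put $R=\sqrt N$. We drop the index $N$ in this section. The field $F(t,\cdot)$ is smooth, bounded and Lipschitz, so we can define
\begin{equation}\label{eq:frame}
 \Theta(t)=\alpha\int_0^tF(s,\Theta(s))\,\dif s,\qquad Y_i=X_i-\Theta,\qquad\bar b_i=b_i-F(t,\Theta(t)).
\end{equation}
Then $\dif Y_i=\dif B_i+\alpha\bar b_i\dif t$. Put $\omega(r)=1+rR^{-1/2}$. This weight allows the total energy to exceed the order $N$, and tends to one at every fixed scale.

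The following proposition gives \eqref{eq:tempered} for $\bY$, uniformly in $N$.

\begin{proposition}\label{prop:apriori}
For $T,\delta>0$ there is $C$ such that, for all large $N$, the following hold for all $t\le T$ with probability at least $1-\delta$.
\begin{enumerate}[label=\textnormal{(\alph*)},leftmargin=*]
\item $\cT(t)\le CR^{9/4}$ and $|\Theta(t)|\le R^{1/2}$.
\item $\cE_t(z+\Theta(t),r)\le Cr^2\omega(r)$ for $|z|\le R^{1/2}/2$ and $r\ge2\jb z^\eps$.
\item If $|x_i|\le R^{1/2}/4$, then $|Y_i(t)-x_i|^2+\int_0^T|\bar b_i|^2\dif s\le C\jb{x_i}^{2\eps}$. For all other labels, $|Y_i(t)|\ge R^{1/2}/8$.
\end{enumerate}
\end{proposition}
\begin{proof}
In Steps 1--4, constants $C$ depend only on $A,T,\beta$. We use that a continuous local martingale $\mathsf M$ started from zero satisfies
\begin{equation}\label{eq:expmart}
 \prob\Big(\sup_t\big\{\mathsf M_t-\tfrac\lambda2[\mathsf M]_t\big\}>u\Big)\le\me^{-\lambda u},\qquad\lambda,u>0.
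\end{equation}

\smallskip\noindent\emph{Step 1: the total energy.}
Since the logarithm is harmonic,
\[
 \dif\cW=\Big(N-\alpha\sum_i|b_i|^2\Big)\dif t-\sum_ib_i\cdot\dif B_i.
\]
By \eqref{eq:H2}, Lemma~\ref{lem:total} and \eqref{eq:expmart} with $\lambda=\alpha$ and $u=N$,
\begin{equation}\label{eq:global}
 \sup_{t\le T}\cT(t)+\int_0^T\sum_i|b_i|^2\dif t\le CR^{9/4}
\end{equation}
with probability at least $1-\me^{-\alpha N}$. We work on this event.

\smallskip\noindent\emph{Step 2: localised energies.}
We shall choose a constant $Z_*$, and then a large dyadic $r_0\ge8$. Let $L$ be the largest dyadic number below $R/200$. Define an auxiliary frame by $\dot\Theta^0=\alpha F_{>r_0}(t,\Theta^0)$, $\Theta^0(0)=0$, and write $z_t=z+\Theta^0(t)$. Let $\mathcal P$ be the set of pairs $(z,r)$ with
\[
 z\in\mathbb Z^2,\quad|z|\le R^{1/2},\qquad r\text{ dyadic},\quad\max\{r_0,2\jb z^\eps\}\le r\le L.
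\]
Fix a smooth $\chi_0$ with $\indi_{B(0,2)}\le\chi_0\le\indi_{B(0,3)}$. For $(z,r)\in\mathcal P$ put $\chi=\chi_0((\cdot-z_t)/r)$, $v_i=b_i-F_{>r}(z_t)$, and
\[
 \cH(z,r)=\frac12\sum_{i\ne j}\chi\Big(\frac{X_i+X_j}2\Big)U(X_{ij})+\frac12\int_1^r\int\chi D_s^2\,\frac{\dif s}{s^3},
 \qquad\cD(z,r)=\sum_{X_i\in B(z_t,r)}|v_i|^2.
\]
The definition of $\cD$ is also used for $r>L$. Counting close pairs by \eqref{eq:count2} gives $\cE(z_t,r)\le C(r^2+\cH)$ and $\cH\le C\cE(z_t,4r)$. Define
\[
 Z_t=1+\max_{\mathcal P}\frac{\cH_t(z,r)}{r^2\omega(r)},\qquad
 \Delta_t=\max_{\mathcal P}\frac1{r^2\omega(r)}\int_0^t\cD_s(z,r)\,\dif s.
\]
The process $Z$ is continuous, and $Z_0\le C$ by \eqref{eq:H1}. We argue up to the first time at which $Z=Z_*$.

Fix $(z,r)\in\mathcal P$, and put $Q=Z_tr^2\omega(r)$ and $\cD'=\cD(z,8r)$. Radii above $L$ are controlled by \eqref{eq:global} and Lemma~\ref{lem:total}. Therefore
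\begin{equation}\label{eq:allscales}
 \cE(z_t,r')\le CZ_tr'^2\omega(r')\quad(r'\ge r),\qquad\int_0^t\cD'\dif s\le C(1+\Delta_t)r^2\omega(r).
\end{equation}
Now sum \eqref{eq:deriv} over scales as in Lemma~\ref{lem:field}, using $\omega(2r)\le2\omega(r)$, $\omega(r+|z|)\le2\omega(r)$ and $\log\jb z\le C\log r$. This gives
\begin{equation}\label{eq:flow}
 \sup_{B(z_t,8r)}|\nabla F_{>r}|\le\frac{CQ^{1/2}}{r^2},\qquad
 |F_{>r}(z_t)-F_{>r_0}(\Theta^0)|\le\frac{CQ^{1/2}\log r}r.
\end{equation}
It also gives $|\dot\Theta^0|\le CZ_*^{1/2}R^{1/4}\log R$. For large $N$ we thus have $|\Theta^0|\le R^{1/2}/2$, and the background is constant on $B(z_t,100r)$. Since $Q\le2Z_*r^{5/2}$, we can take $r_0$ so large, depending on $Z_*$, that
\begin{equation}\label{eq:small}
 r^{-2}Q^{1/2}\log Q\le r^{-1/2}.
\end{equation}
Note that $\log r\le\log Q$.

\smallskip\noindent\emph{Step 3: the gradient of $\cH$.}
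We claim that
\begin{equation}\label{eq:gradient}
 \nabla_i\cH=-\chi(X_i)v_i+g_i,\qquad\sum_i|g_i|^2\le CQ+Cr^{-1/2}\cD',
\end{equation}
with $g_i=0$ unless $X_i\in B(z_t,4r)$. Differentiate $\cH$, and replace the weight by $\chi(X_i)$ wherever it is not differentiated. By \eqref{eq:scales} the resulting main term is
\[
 -\chi(X_i)\{b_i^1+F_{1,r}(X_i)\}=-\chi(X_i)\{v_i-F_{>r}(X_i)+F_{>r}(z_t)\}.
\]
Since $|\nabla\chi|\le C/r$, we obtain $|g_i|\le C(g_i^{(1)}+g_i^{(2)}+g_i^{(3)})$, where
\[
 g_i^{(1)}=\frac{Q^{1/2}}r,\qquad
 g_i^{(2)}=\frac1r\int_1^r\int_{B(X_i,s/2)}|D_s|\,\frac{\dif s}{s^3},\qquad
 g_i^{(3)}=\frac1r\sum_j\Big(1+\log\frac1{|X_{ij}|}\Big).
\]
The last sum is over the particles of $B(z_t,4r)$ with $0<|X_{ij}|\le1$.

By \eqref{eq:count} and \eqref{eq:small}, $B(z_t,4r)$ contains at most $Cr^2$ particles, so $\sum_i(g_i^{(1)})^2\le CQ$. Again by \eqref{eq:count},
\[
 \sum_i\Big(\int_{B(X_i,s/2)}|D_s|\Big)^2\le Cs^2(s^2+Q^{1/2})\int_{B(z_t,5r)}D_s^2.
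\]
Minkowski's inequality and Cauchy--Schwarz in $s$ give
\[
 \sum_i(g_i^{(2)})^2\le\frac{CQ}{r^2}\int_1^r(s^2+Q^{1/2})\frac{\dif s}s\le CQ.
\]
Let $d$ be the least distance between two particles in $B(z_t,4r)$. Then $\sum_ig_i^{(3)}\le CQ/r$ and $\max_ig_i^{(3)}\le Cr^{-1}Q^{1/2}(1+\log_+(1/d))$.

We bound $1/d$ by the dissipation. We may assume that $d$ is so small that $\Phi\ge1/2$ at distance $d$. Let $\bar x$ be the midpoint of the closest pair and $e$ the unit vector along it. Let $\sigma_i=\pm1$ be the sign of $(X_i-\bar x)\cdot e$. Take a $1$-Lipschitz function $\psi$ with $\indi_{B(\bar x,1)}\le\psi\le\indi_{B(\bar x,2)}$, and write $\psi_i=\psi(X_i)$. Then
\[
 \sum_i\sigma_i\psi_i\,e\cdot b_i^1=\frac12\sum_{i\ne j}\big\{(\sigma_i-\sigma_j)\psi_i+\sigma_j(\psi_i-\psi_j)\big\}\,e\cdot K_1(X_{ij}).
\]
The terms containing $\sigma_i-\sigma_j$ are nonnegative, and the closest pair contributes at least $1/d$. The other terms sum to $O(n(\bar x)^2)=O(Q)$. On the left there are $O(Q^{1/2})$ nonzero terms, and $|b_i^1|\le|b_i-F_{>8r}(z_t)|+CQ^{1/2}$. Hence $1/d\le C(Q+\cD')$. Using $\log(Q+\cD')\le\log Q+\cD'/Q$ and \eqref{eq:small},
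\[
 \sum_i(g_i^{(3)})^2\le Cr^{-2}Q^{3/2}\log(Q+\cD')\le Cr^{-1/2}(Q+\cD').
\]
This proves \eqref{eq:gradient}.

\smallskip\noindent\emph{Step 4: closing the estimate.}
Translation invariance gives $\sum_i\nabla_i\cH+\nabla_z\cH=0$, and $|\nabla_z\cH|\le CQ/r$. The drift of $\cH$ is therefore
\[
 \alpha\sum_i\nabla_i\cH\cdot v_i+\alpha\nabla_z\cH\cdot\{F_{>r_0}(\Theta^0)-F_{>r}(z_t)\}+\frac12\sum_i\Delta_i\cH.
\]
The second term is at most $CQ$, by \eqref{eq:flow} and \eqref{eq:small}. So is the third. Indeed, the Laplacian of a pair term is $\frac12U\Delta\chi+4\pi\chi\vartheta$, because the cross terms cancel. The integral term contributes
\[
 \int_1^r\int\chi\big(D_s\Delta D_s+|\nabla\phi_s|^2*\mu\big)\frac{\dif s}{s^3},
\]
and $\int\chi D_s\Delta D_s\le\frac12\int D_s^2\Delta\chi$, while $\int|\nabla\phi_s|^2$ does not depend on $s$.

We have $\sum_{X_i\in B(z_t,4r)}|v_i|^2\le2\cD'+CQ$. If $0<\eta<1$ and $r_0\ge\eta^{-4}$, then \eqref{eq:gradient} gives
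\[
 \sum_i\big(|g_i||v_i|+|g_i|^2\big)\le C\eta\cD'+C\eta^{-1}Q.
\]
The martingale part $\mathsf M$ of $\cH$ has $\dif[\mathsf M]\le2\sum_i(\chi(X_i)|v_i|^2+|g_i|^2)\dif t$. Apply \eqref{eq:expmart} with $\lambda=\alpha/2$ and $u=r^2$, for every pair in $\mathcal P$. The total exceptional probability is at most $C\sum_{r\ge r_0}r^{2/\eps}\me^{-\alpha r^2/2}$, which is below $\delta/3$ for large $r_0$. Outside the exceptional event,
\[
 \cH_t+\frac\alpha2\int_0^t\cD\,\dif s\le\cH_0+r^2+C\int_0^t(\eta\cD'+\eta^{-1}Q)\,\dif s.
\]
Divide by $r^2\omega(r)$, use \eqref{eq:allscales} and maximise over $\mathcal P$:
\[
 Z_t+\Delta_t\le C+C\eta\Delta_t+C\eta^{-1}\int_0^tZ_s\,\dif s.
\]
Fix $\eta$ with $C\eta\le1/2$. Gronwall's lemma gives $Z_t+\Delta_t\le C'$, where $C'$ does not depend on $Z_*$, $r_0$ or $N$. With $Z_*=2C'$ the level $Z_*$ is never reached, so this bound holds on $[0,T]$.

\smallskip\noindent\emph{Step 5: the frame $\Theta$ and the individual paths.}
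Constants may now depend on $r_0$. By \eqref{eq:deriv} and \eqref{eq:flow},
\[
 |F(\Theta^0+y)-F_{>r_0}(\Theta^0)|\le C\jb y^\eps,\qquad|y|\le R^{1/2}/2.
\]
Hence $|\Theta-\Theta^0|\le C$ on $[0,T]$. This proves (a), and (b) follows from \eqref{eq:allscales} by enlarging discs. The bound on $\Delta_T$ and \eqref{eq:flow} also give, for every label $i$,
\begin{equation}\label{eq:single}
 \int_0^T\indi_{\{Y_i\in B(z,\rho)\}}|\bar b_i|^2\dif t\le C_1\rho^2,\qquad|z|\le\frac{R^{1/2}}2,\quad2\jb z^\eps\le\rho\le R^{1/2}.
\end{equation}
Put $\rho_i=C_2\jb{x_i}^\eps$. We have $\#\{i:|x_i|\le u\}\le Cu^2$ for $u\ge1$, by \eqref{eq:H1} and $N=R^2$. So for large $C_2$, with probability at least $1-\delta/3$, each $B_i$ oscillates by at most $\rho_i/2$ on $[0,T]$. Also $\rho_i\le CR^{2\eps}$, by \eqref{eq:global}.

Let $O_i=\{z:|z|\le R^{1/2}/2,\ 2\jb z^\eps\le\rho_i\}$. By \eqref{eq:single} and Cauchy--Schwarz, if $Y_i$ is at a point $z\in O_i$, it needs time at least $c=(4\alpha^2C_1)^{-1}$ to leave $B(z,\rho_i)$. While it remains in $O_i$, it therefore moves by at most $(1+T/c)\rho_i$, and its path is covered by at most $1+T/c$ such discs.

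If $|x_i|\le R^{1/2}/4$, then $O_i$ contains $B(x_i,(2+T/c)\rho_i)$ once $C_2$ and $N$ are large. With \eqref{eq:single}, this proves the first part of (c). For the other labels $O_i$ contains $B(0,R^{1/2}/4)$, and the annulus $R^{1/2}/8<|z|<R^{1/2}/4$ is too wide to be crossed.
\end{proof}

\section{Convergence and the Markov property}\label{sec:conv}
The bounds of the previous section give limit points, and uniqueness identifies them. Labels absent from the $N$-particle system are given constant paths.

\begin{proposition}\label{prop:convergence}
Let $(\bx^N)$ be an admissible approximation of $\bx\in\fX$. Then $\bY^N=\bX^N-\Theta^N$ converges in law to a tempered solution $\bY$ of \eqref{eq:isde}. For each fixed $r$, the process $F_{1,r}(\cdot,\Theta^N)$ converges jointly to the field $F_{1,r}(\cdot,0)$ of $\bY$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:apriori}(c), each $Y_i^N$ is tight. Let $C_T^N\in[0,\infty]$ be the best constant in that proposition. Along a subsequence, Skorokhod's theorem lets us assume that $(\bY^N,\bB,(C_T^N)_{T\in\N})$ converges almost surely. The limits of the $C_T^N$ are finite. The limiting $B_i$ are independent Brownian motions for the filtration generated by the limiting pair $(\bY,\bB)$.

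By (c) and $\bx^N\to\bx$, the labels which visit a bounded set before time $T$ lie in one finite set for all large $N$. The configurations therefore converge locally, uniformly in $t\le T$, and this gives the last assertion. Since $\omega(r)\to1$, part (b) and Fatou's lemma give $\sup_{t\le T}\|\bY(t)\|<\infty$. Part (b) also keeps the particles in any bounded set uniformly separated. For fixed $i$ and large $N$,
\[
 \bar b_i=\sum_jK_r(Y_i^N-Y_j^N)-F_{1,r}(\Theta^N)+\{F_{>r}(X_i^N)-F_{>r}(\Theta^N)\}.
\]
The first two terms converge uniformly on $[0,T]$. For large $r$, the last is at most $C|Y_i^N|\omega(r)^{1/2}/r$ by (b) and \eqref{eq:deriv}. Letting $N\to\infty$ and then $r\to\infty$ gives $\bar b_i\to b_i(\bY)$ uniformly on $[0,T]$. Thus $\bY$ solves \eqref{eq:isde}, and it is tempered by (c). By Theorem~\ref{thm:unique} its law does not depend on the subsequence.
\end{proof}

The state space is preserved and the solution class is stable under restarting, so the Markov property follows from uniqueness.

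\begin{proposition}\label{prop:markov}
Part \textnormal{(ii)} of Theorem~A holds.
\end{proposition}
\begin{proof}
Equation \eqref{eq:isde} expresses $\bB$ as a Borel adapted functional of $\bX$. The laws of tempered solutions are thus characterised by countably many martingale identities and one Borel event of full probability. They form a Borel set of measures, on which the map to the starting point is injective. Its inverse $\bx\mapsto P_\bx$ is Borel by the Lusin--Souslin theorem.

Let $\sigma$ be a finite stopping time of the canonical filtration. Under a regular conditional distribution given the past at $\sigma$, the shifted path almost surely solves \eqref{eq:isde} from $\bX(\sigma)$; see \cite[Section 6.2]{SV}. It satisfies \eqref{eq:tempered}, because $\jb{X_i(\sigma)}$ is comparable to $\jb{x_i}$ uniformly in $i$. By Theorem~\ref{thm:unique} its law is $P_{\bX(\sigma)}$.

Finally let $\bx^n\to\bx$ with bounded norms, and fix a metric for weak convergence. By Proposition~\ref{prop:convergence}, we can restrict $\bx^n$ to a disc so large that the law of the corresponding $\bY^{N_n}$ is within $1/n$ of $P_{\bx^n}$. We may take the radii and $N_n$ increasing to infinity. By Lemma~\ref{lem:truncation} these restrictions form an admissible approximation of $\bx$. Hence $P_{\bx^n}\to P_\bx$.
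\end{proof}

\section{The data at infinity}\label{sec:data}
It remains to compute the translation $\Theta^N$. Interior modes relax at rate $\beta$, while the centre of mass relaxes at rate $\beta/2$.

\begin{proposition}\label{prop:data}
Part \textnormal{(ii)} of Theorem~B holds.
\end{proposition}
\begin{proof}
Let $L$ be as in Section~\ref{sec:bounds}. We work on the event of Proposition~\ref{prop:apriori}, and $o(1)$ denotes a term which tends to zero in probability, uniformly in $t\le T$.

\smallskip\noindent\emph{Step 1: scales below $L$.}
Repeat the proof of Proposition~\ref{prop:relax} for $\bY^N$ at the origin, using the last assertion of Lemma~\ref{lem:stress} and Proposition~\ref{prop:apriori}(b). Now $c=-F_{1,r}(\Theta^N)=O(\omega(r)^{1/2}\log r)$, and $n^2+|F-c|^2$ has integral $O(r^2\omega(r))$ in the moving frame. For $4\le r<L$ we find that
\[
 \sup_{t\le T}\big|f_r(t,\Theta^N(t))-\me^{-\beta t}f_r(0,0)\big|
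\]
has $L^2$ norm at most $Cr^{-1}\omega(r)\log r$ on our event. The sum over dyadic $r\in[r_1,L)$ is at most $C(r_1^{-1}\log r_1+R^{-1/2}\log^2R)$.

\smallskip\noindent\emph{Step 2: scales above $L$.}
By Lemma~\ref{lem:total} and Proposition~\ref{prop:apriori}(a), $F_{>L}(t,\Theta^N)=F_{>L}(t,0)+o(1)$. Put $\bar X=N^{-1}\sum_iX_i^N$ and $\Psi(y)=(K-K_L)(y)-y/N$. Then
\[
 F_{>L}(t,0)=-\bar X(t)-\nu_t(\Psi).
\]
Summing \eqref{eq:finite} over $i$ gives $\bar X(t)=\me^{-\beta t/2}\xi+o(1)$. We show that
\begin{equation}\label{eq:Psi}
 \nu_t(\Psi)=\me^{-\beta t}\nu_0(\Psi)+o(1).
\end{equation}
The point is that $\Psi$ vanishes on the boundary of the droplet: $|\Psi(y)|\le CR^{-2}\big||y|-R\big|$ for $|y|\ge R/2$.

Put $\ell=R^{1/3}$. Take a cutoff $\chi$, varying on the scale $\ell$, with $\indi_{B(0,R-2\ell)}\le\chi\le\indi_{B(0,R-\ell)}$. Then $|\nabla(\chi\Psi)|\le CR^{-2}$ and $|\nabla^2(\chi\Psi)|\le CR^{-2}\ell^{-1}$. Apply \eqref{eq:ito} to $\bX^N$ and $\chi\Psi$. By \eqref{eq:stress} with $c=0$ and Lemma~\ref{lem:total}, $|\varrho_t|\le CR^{1/4}/\ell\to0$. The quadratic variation is $O(R^{-2})$. So \eqref{eq:Psi} holds for $\chi\Psi$.

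Let $N'$ be the number of particles outside $B(0,R-2\ell)$. Apply \eqref{eq:test} to a cutoff between the radii $R-3\ell$ and $R-2\ell$. By neutrality and Cauchy--Schwarz,
\[
 N'\le6R\ell+C\ell^{-1}(R\ell)^{1/2}\cT^{1/2}\le CR^{3/2}.
\]
Consequently
\[
 |\nu_t((1-\chi)\Psi)|\le CR^{-2}\big\{R\ell^2+\ell N'+(N'\cT)^{1/2}\big\}\le CR^{-1/8}.
\]
This proves \eqref{eq:Psi}, and hence
\[
 F_{>L}(t,\Theta^N(t))=\me^{-\beta t}F_{>L}(0,0)+\xi\big(\me^{-\beta t}-\me^{-\beta t/2}\big)+o(1).
\]

\smallskip\noindent\emph{Step 3: conclusion.}
Adding the two steps gives
\[
 \alpha^{-1}\dot\Theta^N(t)=F_{1,r_1}(t,\Theta^N(t))+\me^{-\beta t}F_{>r_1}(0,0)+\xi\big(\me^{-\beta t}-\me^{-\beta t/2}\big),
\]
up to an error which vanishes in probability as $N\to\infty$ and then $r_1\to\infty$. In the same iterated limit $F_{>r_1}(0,0)\to\gamma$, by the definition of $\gamma$. The first term tends to $p(\bY(t))$, jointly with $\bY^N\to\bY$, by Proposition~\ref{prop:convergence} and Corollary~\ref{cor:pv}. Integrating in time, $\bX^N=\bY^N+\Theta^N$ converges in law to
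\[
 \bY(t)+\alpha\int_0^tp(\bY(s))\,\dif s+\frac{\gamma+\xi}2\big(1-\me^{-\beta t}\big)-\xi\big(1-\me^{-\beta t/2}\big).
\]
By Corollary~\ref{cor:pv} this is \eqref{eq:limit}.
\end{proof}

Neither of the two vectors can be dispensed with.

\begin{proposition}\label{prop:realise}
Part \textnormal{(iii)} of Theorem~B holds.
\end{proposition}
\begin{proof}
Let $u$ be a smooth vector field with compact support in $\{0<|y|<1\}$. Replace each lattice point $x_i$ by $x_i+u(x_i/R')$, and keep the points in $B(0,R')$. For large $R'$, Lemmas~\ref{lem:examples} and~\ref{lem:truncation} apply uniformly, so this is an admissible approximation. The lattice is symmetric, so $p(\bx)=0$ and the unperturbed sums vanish. Taylor expansion and Riemann summation give
\[
 \xi=\frac1\pi\int u(y)\,\dif y,\qquad\gamma=-\frac1\pi\int\nabla K(y)u(y)\,\dif y.
\]
The matrix $\nabla K$ is invertible and homogeneous of degree $-2$. These four real linear functionals of $u$ are therefore independent, and every pair $(\gamma,\xi)$ is attained. The two functions of $t$ in \eqref{eq:limit} are linearly independent, and a nonzero deterministic translation changes the law of $X_1^{\rm pv}(t)$. So distinct pairs give distinct limits.
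\end{proof}

\end{document}
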